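\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\Qb{\overline{\mathbb Q}}
\def\calO{\mathcal O}
\def\calP{\mathcal P}
\def\calD{\mathcal D}
\def\fp{\mathfrak p}
\def\Nm{\mathrm N}
\def\pt{\partial}
\def\b{\beta}
\def\g{\gamma}
\def\ve{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title[Denominators of $G$-functions at points of small height]{Denominators of
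$G$-functions at points of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Andr\'e--Christol and Lam--Litt predicts that a solution of a linear
differential equation is algebraic if its Taylor series at an ordinary point has only
finitely many primes in its denominators. We prove it, for arbitrary initial conditions
and at all but finitely many points of any bounded height, for every equation whose
irreducible factors satisfy the density form of the $p$-curvature conjecture. This is
unconditional for irreducible hypergeometric equations with rational parameters, for
irreducible equations with a logarithmic singularity, and for the Picard--Fuchs equations
of Lefschetz pencils. The proof rests on an inequality, valid in any number of variables
and optimal up to a constant, between the height of the point, its degree, and the density
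of the primes that are missing from the denominators. We illustrate it with the quintic
3-fold and with the Legendre family.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}
\label{sec.intro}

\subsection{A converse}
\label{sub.converse}

Eisenstein showed that only finitely many primes divide the denominators of an algebraic
power series. The converse fails for solutions of differential equations at singular
points, where periods of degenerating families give many integral transcendental series.
At an ordinary point it is expected to hold.

\begin{conjecture}
\label{conj.main}
Let $L\in\Qb(z)[\pt]$ be a linear differential operator, $x\in\Qb$ an ordinary point of
$L$, and
\be
\label{yser}
y=\sum_{m\geq0}a_m(z-x)^m\in\Qb[\![z-x]\!]
\ee
a solution. If only finitely many primes divide the denominators of the $a_m$, then $y$ is
algebraic over $\Qb(z)$.
\end{conjecture}

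This is the case of an ordinary point of a conjecture of Andr\'e and Christol; see
\cite{Christol,Andre:pcurv} and the survey \cite{BCR}. It is also the linear case of the
integrality conjecture of Lam and Litt \cite{LL}. The $p$-curvature conjecture of
Grothendieck and Katz has a hypothesis on all solutions of $L$ at once. Here the hypothesis
concerns a single solution, and Conjecture~\ref{conj.main} is open even for equations whose
$p$-curvature is completely understood.

The known cases restrict either the equation or the initial condition. The method of the
Chudnovskys \cite{CC:groth}, developed by Andr\'e \cite{Andre:book,Andre:pcurv} and Bost
\cite{Bost}, applies when $y'$ or $y'/y$ is algebraic, and more generally when $y$ has a
sufficiently large uniformization. Lam and Litt \cite{LL} treat Picard--Fuchs equations
whose initial condition is the class of an algebraic cycle, together with some further
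cases. At a singular point, the recent paper \cite{tau} finds a positive proportion of the
primes in the denominators of the primitive of Ramanujan's discriminant.

We will allow every initial condition, and restrict the point $x$ instead. Our results apply
when the logarithmic Weil height $h(x)$ is small compared with the logarithm of the degree
of $x$. They say nothing at rational points, so they do not prove
Conjecture~\ref{conj.main} in full.

\subsection{An example}
\label{sub.example}

Consider the Picard--Fuchs operator of the mirror quintic,
\be
\label{quintic}
L=\theta^4-5z(5\theta+1)(5\theta+2)(5\theta+3)(5\theta+4),\qquad \theta=z\pt .
\ee
At $z=0$ it has the integral solution $\sum_m (5m)!\,m!^{-5}z^m$. At an ordinary point, a
general solution has $p^3$ in the denominator of one of $a_{3p},\dots,a_{3p+3}$. For a
single prime $p$ this can be avoided, and $p$ can even be removed from these denominators,
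by imposing congruences on the initial condition. The question is whether one algebraic
initial condition can satisfy such congruences for many primes.

It will follow from Theorem~\ref{thm.log} that there is an absolute constant $C$ with the
following property. If $x$ is a root of unity of order $N\geq3$ and \eqref{yser} is
\emph{any} nonzero solution of \eqref{quintic}, then $p^3$ divides the denominator of one
of $a_{3p},\dots,a_{3p+3}$ for all primes $p$ outside a set of upper logarithmic density
at most $C/\log N$.

The reason is that the congruences are linear in the initial condition, have degree $O(p)$
in the point, and persist when we move along the solution. Taking powers of them, for all
$p$ in a long interval, produces more divisibility than a point of small height and large
degree can support.

\subsection{A definition}
\label{sub.def}

It costs little to work in several variables $z=(z_1,\dots,z_n)$. Fix a number field $K$
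of degree $\kappa$ with ring of integers $\calO$, and an integrable system
\be
\label{system}
\pt_iY=M_iY,\qquad M_i\in\mathrm{Mat}_r(K(z)),\qquad i=1,\dots,n .
\ee
Choose a nonzero $\Delta\in\calO[z]$ such that each $\Delta M_i$ has entries in
$\calO[z]$. A point $x\in\Qb^n$ is called ordinary if $\Delta(x)\neq0$. For a multi-index
$\b$ define matrices $A_\b$ and $B_\b$ by
\be
\label{AB}
\pt^\b Y=A_\b Y,\qquad B_\b=\Delta^{|\b|}A_\b\in\mathrm{Mat}_r(\calO[z]).
\ee

We call \eqref{system} a \emph{$G$-system} if it satisfies Galochkin's condition: there
are $C_0>1$ and positive integers $q_T\leq C_0^{T+1}$ such that $q_TB_\b/\b!$ has entries
in $\calO[z]$ whenever $|\b|\leq T$. Gauss--Manin connections and their subquotients have
this property \cite{Andre:book,DiVizio}. A \emph{$G$-operator} is an operator in one
variable whose companion system is a $G$-system.

Let $Y=\sum_\g Y_\g(z-x)^\g$ be a solution with algebraic coefficients at an ordinary
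point $x$. Let $E(Y)\subset\Qb(z)^r$ be the subspace annihilated by all row vectors
$\ell$ over $\Qb(z)$ with $\ell Y=0$. It is the smallest subconnection that has $Y$ as a
horizontal section. If $v$ is a place of $\Qb$ above a prime $p$, we write $E(Y)_v$ for
the reduction of $E(Y)$ with respect to the Gauss valuation. For all but finitely many
$p$, it is stable under the commuting $p$-curvature operators
\be
\psi_i=(\pt_i-M_i)^p\equiv-A_{pe_i}\pmod p .
\ee

\begin{definition}
\label{def.P}
For $k\geq1$, let $\calP_k(Y)$ be the set of primes $\fp$ of $K$ such that, with $p$ the
residue characteristic, the following hold at every place $v$ of $\Qb$ above $\fp$:
\begin{itemize}
\item[(a)] some product of $k$ of the operators $\psi_i$ does not vanish on $E(Y)_v$;
\item[(b)] $p^{k-1}Y_{p\b}$ is $v$-integral for every $\b$ with $|\b|=k$.
\end{itemize}
\end{definition}

Informally, (a) says that the $p$-curvature predicts a denominator $p^k$, and (b) says
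that $Y$ does not have it. Finitely many primes will never matter. We measure a set
$\calP$ of primes of $K$ by its upper logarithmic density
\be
\label{density}
\delta(\calP)=\limsup_{X\to\infty}\frac1{\kappa\log X}
\sum_{\fp\in\calP,\ p\leq X}\frac{\log\Nm\fp}{p}\in[0,1].
\ee
This number does not change if we enlarge $K$ and replace $\calP$ by the set of primes
above it. Finally, let $h(x)$ be the absolute logarithmic height of $(1:x_1:\dots:x_n)$,
and let $\omega(x)$ be the least degree of a nonzero polynomial in $K[z]$ that vanishes
at $x$. For $n=1$ we have $\omega(x)=[K(x):K]$.

\subsection{Missing primes and heights}
\label{sub.main}

Our main result is the following inequality.

\begin{theorem}
\label{thm.main}
For every $G$-system \eqref{system} and every $k\geq1$ there is a constant $C$ such that
\be
\label{main}
\delta(\calP_k(Y))\,\log\omega(x)\leq C\,(1+h(x))
\ee
for every ordinary point $x\in\Qb^n$ and every solution $Y\in\Qb[\![z-x]\!]^r$.
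\end{theorem}

\begin{corollary}
\label{cor.dense}
Fix $\eta,B>0$. The ordinary points $x$ with $h(x)\leq B$ that carry a solution with
$\delta(\calP_k(Y))\geq\eta$ lie on a hypersurface. For $n=1$ they are finite in number.
\end{corollary}

\begin{remark}
\label{rem.initial}
The constant $C$ does not depend on the height or the field of definition of $Y(x)$. This
is essential, since the hypothesis of Conjecture~\ref{conj.main} gives no control of these,
nor of the finite set of exceptional primes.
\end{remark}

\begin{remark}
\label{rem.sharp}
The right-hand side of \eqref{main} cannot be replaced by a function that is $o(h(x))$ as
$h(x)\to\infty$. The CM points of the Legendre family show this; see
Section~\ref{sub.legendre}.
\end{remark}

The proof has two steps. In Section~\ref{sec.hyper} we attach to each prime of
$\calP_k(Y)$ a hypersurface modulo $\fp$ that contains the graph of $Y$ to order $p$ but
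does not contain its Zariski closure. In Section~\ref{sec.height} we combine these
hypersurfaces into one auxiliary polynomial. Its degree $R$ in the components of $Y$ stays
bounded while its degree $W$ in $z$ tends to infinity. The primes between $W/R$ and $W$
then contribute a divisibility of logarithmic size about $\delta W\log R$, at a cost of
about $Wh(x)$.

Several ingredients are classical. The link between the coefficient of order $p$ and the
$p$-curvature goes back to Katz \cite{Katz:alg} and is central to \cite{LL}. The use of
congruences at many primes to bound a height from below appears in the work of Dobrowolski
\cite{Dobrowolski} and of Bombieri--Zannier \cite{BZ}. Our zero estimate is a Wronskian
argument in the manner of Siegel and Shidlovskii \cite{Shidlovskii}, combined with a
theorem of Waldschmidt \cite{Waldschmidt}.

\subsection{Denominators from logarithms}
\label{sub.log}

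We return to one variable. Write $L_y$ for the minimal operator of $y$ over $\Qb(z)$, and
$d(x)=[\BQ(x):\BQ]$. The denominator of a finite set of algebraic numbers is the least
positive integer that makes all of them integral.

\begin{theorem}
\label{thm.log}
Let $L$ be a $G$-operator of order $r$. There is a constant $C$ with the following
property. Let \eqref{yser} be a solution at an ordinary point $x$, and suppose that some
local monodromy of $L_y$ has a Jordan block of size greater than $k\geq1$. Then the set
$\calP$ of rational primes $p$ for which $p^k$ does not divide the denominator of
$a_{kp},\dots,a_{kp+r-1}$ satisfies
\be
\delta(\calP)\log d(x)\leq C\,(1+h(x)).
\ee
\end{theorem}

Thus, as $x$ runs through points with $h(x)=o(\log d(x))$, the proportion of primes that
occur with the predicted exponent tends to $1$, uniformly in $y$. Examples are roots of
unity, the radicals $a^{1/N}$ of a fixed algebraic number $a$ that is not $0$ or a root of
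unity, and the preperiodic points of a fixed rational map of degree at least $2$.

\subsection{Algebraic solutions}
\label{sub.alg}

For an operator $L$, consider the following condition on its irreducible factors over
$\Qb(z)$.
\begin{itemize}
\item[(GK)] Every irreducible factor of $L$ that has a transcendental solution has nonzero
$p$-curvature at a set of primes of positive upper logarithmic density.
\end{itemize}
The density form of the Grothendieck--Katz conjecture asserts that (GK) always holds.

\begin{theorem}
\label{thm.alg}
Let $L\in\Qb(z)[\pt]$ satisfy \textup{(GK)}. There is a constant $C$ such that
Conjecture~\ref{conj.main} holds for all solutions of $L$ at every ordinary point $x$ with
\be
\label{small}
\log d(x)>C\,(1+h(x)).
\ee
In particular, it holds at all but finitely many points of any bounded height.
\end{theorem}

\begin{corollary}
\label{cor.cases}
The conclusion of Theorem~\ref{thm.alg} holds unconditionally for
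\begin{itemize}
\item[(i)] irreducible Fuchsian operators with a logarithmic singularity;
\item[(ii)] irreducible hypergeometric operators ${}_rF_{r-1}$ with rational parameters;
\item[(iii)] Picard--Fuchs operators of Lefschetz pencils on smooth projective varieties
over $\Qb$.
\end{itemize}
\end{corollary}

Case (i) contains all irreducible Fuchsian operators of order at least $2$ with a point of
maximal unipotent monodromy, such as the Calabi--Yau operators. The results of this and the
previous subsection are proved in Section~\ref{sec.one}.

\subsection{Future directions}
\label{sub.future}

By Remark~\ref{rem.sharp}, integrality of the coefficients near order $p$, for a positive
proportion of the primes, does occur for transcendental solutions at special points. To
reach every point one must therefore use more of the hypothesis of
Conjecture~\ref{conj.main}. The following is a concrete test.

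\begin{question}
Does every nonzero solution of \eqref{quintic} at a rational ordinary point have infinitely
many primes in its denominators?
\end{question}

\section{From denominators to hypersurfaces}
\label{sec.hyper}

In this section and the next we fix a $G$-system, an integer $k\geq1$, an ordinary point
$x$, and a solution $Y$ with initial value $\tau=Y(x)\in\Qb^r$. The letters
$c,c_1,c_2,\dots$ denote positive constants that depend only on $K$, the system and $k$.
The value of $c$ may change from line to line. In contrast, the finite set excluded by the
words ``almost all primes'' may depend on $x$ and $Y$. We put $H=1+h(x)$.

Let $K_1\supset K$ be a number field that contains the coordinates of $x$ and $\tau$. For
a place $v$ of $K_1$, the absolute value $|\cdot|_v$ extends the usual one on $\BQ$, and
$d_v=[K_{1,v}:\BQ_v]/[K_1:\BQ]$. The norm $\|\cdot\|_v$ of a vector is the maximum of the
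absolute values of its entries.

\subsection{Higher derivatives}
\label{sub.der}

We begin with the size and the reduction of the matrices \eqref{AB}.

\begin{lemma}
\label{lem.size}
We have $\deg B_\b\leq c|\b|$. Moreover, if
$\mu_v(T)=\max\big(1,\max_{|\g|\leq T}\|Y_\g\|_v\big)$, then
\be
\label{mu}
\sum_v d_v\log\mu_v(T)\leq c\,(T+1)H+h(\tau).
\ee
\end{lemma}

\begin{proof}
The recursion
\be
B_{\b+e_i}=\Delta\,\pt_iB_\b-|\b|(\pt_i\Delta)B_\b+B_\b\,\Delta M_i
\ee
gives the bound on the degree. It also shows that, at each archimedean place, the sum of
the absolute values of the coefficients of $B_\b$ is at most $c^{|\b|+1}|\b|!$. Since
$|\b|!\leq n^{|\b|}\b!$, the same sum for $B_\b/\b!$ is at most $c^{|\b|+1}$.

The left-hand side of \eqref{mu} is the projective height of the vector
$(1,(Y_\g)_{|\g|\leq T})$, and $Y_\g=\Delta(x)^{-|\g|}B_\g(x)\tau/\g!$. Multiply this
vector by $q_T\Delta(x)^T$. Its entries become polynomials of degree at most $cT$ in $x$
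and at most $1$ in $\tau$. Their coefficients lie in $\calO$, and the sum of their
absolute values is at most $c^{T+1}$ at each archimedean place. This proves \eqref{mu}.
\end{proof}

\begin{lemma}
\label{lem.cong}
For every prime $p$ and all multi-indices $\b,\g$, we have
\be
\label{cong}
A_{\g+p\b}\equiv A_\g A_{p\b}\pmod{p\,\calO[z,\Delta^{-1}]}.
\ee
In particular, $A_{p\b}\equiv(-1)^{|\b|}\psi_1^{\b_1}\cdots\psi_n^{\b_n}$.
\end{lemma}

\begin{proof}
Apply $\pt^{p\b}$ to $\pt^\g Y=A_\g Y$. Leibniz's rule gives
\be
A_{\g+p\b}=\sum_{\lambda\leq p\b}\frac{(p\b)!}{(p\b-\lambda)!}\,
\frac{\pt^\lambda A_\g}{\lambda!}\,A_{p\b-\lambda}.
\ee
The operator $\pt^\lambda/\lambda!$ preserves $\calO[z,\Delta^{-1}]$. If $\lambda_i\geq1$
for some $i$, then the first factor is a multiple of $p\b_i$. So only $\lambda=0$ survives
modulo $p$.
\end{proof}

\subsection{The Zariski closure of a solution}
\label{sub.closure}

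Let $t=(t_1,\dots,t_r)$ be new variables, and put
\be
I=\{Q\in\calO[z,t]\;|\;Q(z,Y(z))=0\},\qquad S=\calO[z,t]/I .
\ee
The ring $S$ is a domain that contains $\calO[z]$. We write $S_K=S\otimes_\calO K$ and
$S_\fp=S\otimes_\calO\calO_\fp$, where $\calO_\fp$ is the localization at $\fp$.

Let $Z\subset\mathbb A^{n+r}_{\Qb}$ be the Zariski closure of the graph of $Y$. It is
irreducible, it dominates $\mathbb A^n$, and its conjugates over $K$ are the geometric
components of $\mathrm{Spec}\,S_K$. By spreading out \cite[\S9.7]{EGA}, for almost all
$\fp$ the ring $S/\fp S$ is reduced, and its geometric components are the reductions $Z_v$
of $Z$ at the places $v$ above $\fp$. The number of these components is bounded
independently of $\fp$.

\begin{lemma}
\label{lem.span}
For almost all primes $p$ and all places $v$ of $\Qb$ above $p$, the following holds. If
$\ell(z)$ is a row vector of polynomials over the residue field of $v$ that does not
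annihilate $E(Y)_v$, then $\ell(z)t$ does not vanish identically on $Z_v$.
\end{lemma}

\begin{proof}
A linear form $\ell t$ over $\Qb(z)$ vanishes on the generic fiber of
$Z\to\mathbb A^n$ exactly when $\ell Y=0$. We are in characteristic zero, so the geometric
points of that fiber span $E(Y)$ after extension of scalars. Choose points
$\sigma_1,\dots,\sigma_s$ of the fiber that form a basis of this span. They are defined
over a finite extension $F$ of $K_2(z)$, where $K_2$ is a number field over which $Z$ and
$E(Y)$ are defined.

For almost all $p$, and every extension to $F$ of a Gauss valuation above $p$, the
$\sigma_i$ are integral and their reductions are linearly independent. These reductions
then span $E(Y)_v$ after extension of scalars, and the points $(z,\sigma_i)$ reduce to
points of $Z_v$. So $\ell(z)t$ is nonzero at one of these points.
\end{proof}

\subsection{A linear form for each prime}
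\label{sub.form}

We can now convert the two conditions of Definition~\ref{def.P} into a single polynomial.

\begin{proposition}
\label{prop.form}
There is an integer $c_1\geq2$ such that, for almost all $\fp\in\calP_k(Y)$, there exists
$P_\fp\in\calO[z,t]$, linear in $t$ and of degree at most $c_1p$ in $z$, with the
following properties.
\begin{itemize}
\item[(i)] $P_\fp$ is not a zero divisor in $S/\fp S$.
\item[(ii)] At every place $v$ of $K_1$ above $\fp$, the point $x$ and the $Y_\g$ with
$|\g|<p$ are integral, and the Taylor coefficients of $P_\fp(z,Y(z))$ at $x$ of degree
less than $p$ are divisible by $p$.
\end{itemize}
\end{proposition}

\begin{proof}
We take for $P_\fp$ an $\calO$-linear combination of the entries of the vectors
$B_{p\b}(z)t$ with $|\b|=k$. Its degree in $z$ is at most $c_1p$ by Lemma~\ref{lem.size}.

By condition (a) and Lemmas~\ref{lem.cong} and~\ref{lem.span}, on each geometric component
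of $S/\fp S$ one of these entries is nonzero. Hence the combinations that vanish on a given
component form a proper subspace of the space of all combinations over $\calO/\fp$. For
almost all $\fp$ there are fewer components than elements of $\calO/\fp$, so these
subspaces do not cover the whole space. Choose a combination outside all of them. Since
$S/\fp S$ is reduced, this gives (i).

For (ii) we may assume that $p>k$, and that $x$, $\tau$ and $\Delta(x)^{-1}$ are integral
at all places above $p$. Then $Y_\g=A_\g(x)\tau/\g!$ is integral for $|\g|<p$. If
$|\b|=k$, then $(p\b)!$ is divisible by $p^k$, so condition (b) gives
\be
A_{p\b}(x)\tau=(p\b)!\,Y_{p\b}\equiv0\pmod p .
\ee
By \eqref{cong}, for $|\g|<p$ the coefficient of $(z-x)^\g$ in $\pt^{p\b}Y$ is
\be
\frac{A_{\g+p\b}(x)\tau}{\g!}\equiv\frac{A_\g(x)A_{p\b}(x)\tau}{\g!}\equiv0\pmod p .
\ee
Since $B_{p\b}Y=\Delta^{kp}\,\pt^{p\b}Y$, property (ii) follows.
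\end{proof}

\section{From hypersurfaces to heights}
\label{sec.height}

In this section we prove Theorem~\ref{thm.main}. We may assume that
$\delta=\delta(\calP_k(Y))$ is positive.

\subsection{The choice of degrees}
\label{sub.degrees}

Put
\be
\label{R0}
m=\lceil c_2H/\delta\rceil,\qquad R_0=2^m,\qquad \ve=2^{-n-3r}.
\ee
The constant $c_2$ will be fixed in Lemma~\ref{lem.vanish}, and is large enough that
$R_0\geq c_1$. For a positive integer $\nu$, let $J$ be the set of $\fp\in\calP_k(Y)$ with
$R_0^{\nu-1}<p\leq R_0^\nu$. There are infinitely many $\nu$ for which
\be
\label{window}
\frac1\kappa\sum_{\fp\in J}\frac{\log\Nm\fp}{p}\geq\frac\delta2\log R_0 ,
\ee
since otherwise summation over $\nu$ would bound the density \eqref{density} by
$\delta/2$. We take such a $\nu$ that is sufficiently large in terms of all other data,
including $x$, $Y$ and $R_0$. In particular, Proposition~\ref{prop.form} applies to every
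$\fp\in J$, and the primes $p$ involved are unramified in $K$. Put $W_0=c_1R_0^\nu$.

Let $V(W,R)\subset S_K$ be the image of the polynomials of degree at most $W$ in $z$ and
at most $R$ in $t$, and let $\rho(W,R)$ be its dimension over $K$. Since $K[z]$ embeds in
$S_K$,
\be
\binom{W+n}{n}\leq\rho(W,R)\leq\binom{W+n}{n}(R+1)^r .
\ee
Therefore
\be
\frac{\rho(2^mW_0,2^mR_0)}{\rho(W_0,R_0)}\leq2^{mn}(R_0^2+1)^r\leq\ve^{-m}.
\ee
So there is an index $0\leq i<m$ such that $W=2^iW_0$ and $R=2^iR_0$ satisfy
\be
\label{double}
\rho(W,R)\geq\ve\,\rho(2W,2R).
\ee
We fix these values of $W$ and $R$. Note that $2R\leq R_0^2$, while $W\to\infty$ with
$\nu$.

For $\fp\in J$ put $j_\fp=\lfloor W/(c_1p)\rfloor$. Then $1\leq j_\fp\leq R$ and
$j_\fp\geq W/(2c_1p)$. Thus $P_\fp^{j_\fp}$ has degree at most $W$ in $z$ and at most $R$
in $t$. By \eqref{window},
\be
\label{Lambda}
\Lambda:=\frac1\kappa\sum_{\fp\in J}j_\fp\log\Nm\fp\;\geq\;\frac{\delta W\log R_0}{4c_1}.
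\ee

\subsection{An auxiliary polynomial}
\label{sub.aux}

The next lemma gives a polynomial whose divisibility along $Y$ exceeds its size by a
definite proportion.

\begin{lemma}
\label{lem.aux}
There is $Q\in\calO[z,t]\setminus I$, of degree at most $2W$ in $z$ and at most $2R$ in
$t$, whose coefficients have absolute value at most $c\,e^{(1-\ve)\Lambda}$ at every
archimedean place, and whose image in $S_\fp$ satisfies
\be
\label{ideal}
Q\in p^{j_\fp}S_\fp+P_\fp^{j_\fp}S_\fp\qquad\text{for all }\fp\in J .
\ee
\end{lemma}

\begin{proof}
Write $\rho=\rho(2W,2R)$ and $\rho'=\rho(W,R)$. Fix $\fp\in J$, and abbreviate $j=j_\fp$
and $P=P_\fp$. The $\calO_\fp$-modules
\be
U=V(2W,2R)\cap S_\fp,\qquad U'=V(W,R)\cap S_\fp
\ee
have ranks $\rho$ and $\rho'$. Multiplication by $P^j$ maps $U'$ injectively into $U$.

We claim that $U/P^jU'$ is torsion-free. Suppose that $pf=P^jg$ with $f\in U$ and
$g\in U'$. By Proposition~\ref{prop.form}(i), $g\in pS_\fp$. Then $g/p\in U'$ and
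$f=P^j(g/p)$, which proves the claim.

A torsion-free module of rank $\rho-\rho'$ over a discrete valuation ring has dimension at
most $\rho-\rho'$ modulo the maximal ideal, whether or not it is finitely generated. Hence
\be
\#\,U/(p^jU+P^jU')\leq(\Nm\fp)^{j(\rho-\rho')}.
\ee
By \eqref{double}, the product of these bounds over $\fp\in J$ is at most
$e^{\kappa\rho(1-\ve)\Lambda}$.

Choose $\rho$ monomials, of degrees at most $2W$ in $z$ and $2R$ in $t$, whose images form
a basis of $V(2W,2R)$. Consider their linear combinations with coefficients in $\calO$
whose coordinates in a fixed $\BZ$-basis of $\calO$ lie in $[0,e^{(1-\ve)\Lambda}]$. There
are more than $e^{\kappa\rho(1-\ve)\Lambda}$ of them. So two have the same class in all
the above quotients, and their difference is the required $Q$.
\end{proof}

\subsection{Vanishing}
\label{sub.vanish}

Put
\be
f(z)=Q(z,Y(z))=\sum_\g f_\g(z-x)^\g,\qquad T=\lfloor W/R_0^3\rfloor .
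\ee
The series $f$ is nonzero because $Q\notin I$. Since $W<c_1R_0^{\nu+1}$ and
$c_1\leq R_0$, we have $T<p$ for all $\fp\in J$. Also $2R(T+1)\leq W$ for large $\nu$.

\begin{lemma}
\label{lem.vanish}
If $c_2$ is large enough, then $f_\g=0$ for all $|\g|\leq T$.
\end{lemma}

\begin{proof}
Let $|\g|\leq T$. We bound $f_\g\in K_1$ at each place $v$.

Suppose first that $v$ lies above some $\fp\in J$. Substituting $Y$ for $t$ and truncating
in degree $T$ gives a ring homomorphism on $S_\fp$. By Proposition~\ref{prop.form}(ii) and
$T<p$, its values have $v$-integral coefficients, and it sends $P_\fp$ to a multiple of
$p$. So \eqref{ideal} gives
\be
|f_\g|_v\leq|p|_v^{j_\fp}.
\ee
These places together contribute at most $-\Lambda$ to $\sum_vd_v\log|f_\g|_v$.

At every other finite place,
\be
|f_\g|_v\leq\max(1,\|x\|_v)^{2W}\mu_v(T)^{2R}.
\ee
At an archimedean place the same bound holds with the additional factor
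\be
c\,e^{(1-\ve)\Lambda}\,(2W+1)^n(2R+1)^r\,2^{2W}(T+1)^{2nR}.
\ee
As $R$ is bounded independently of $\nu$, this factor is at most $e^{(1-\ve)\Lambda+cW}$
for large $\nu$.

Suppose that $f_\g\neq0$. The product formula and \eqref{mu} give
\be
\ve\Lambda\leq cW+2Wh(x)+2R\big(c\,(T+1)H+h(\tau)\big)\leq c_3WH
\ee
for large $\nu$, where $c_3$ does not depend on $c_2$. On the other hand, \eqref{R0} and
\eqref{Lambda} give
\be
\ve\Lambda\geq\frac{\ve c_2\log2}{4c_1}\,WH .
\ee
This is a contradiction once $c_2>4c_1c_3/(\ve\log2)$.
\end{proof}

\subsection{A Wronskian}
\label{sub.wronskian}

We now eliminate the variables $t$. Put $N=(2R+1)^r$.

\begin{lemma}
\label{lem.wronskian}
There is a nonzero polynomial $F\in K[z]$ of degree at most $N(2W+cN)$ that vanishes to
order at least $T-N$ at $x$.
\end{lemma}

\begin{proof}
The commuting derivations
\be
\calD_i=\pt_i+\sum_{a=1}^r(M_it)_a\frac{\pt}{\pt t_a}
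\ee
act on the $K(z)$-vector space of polynomials in $t$ of degree at most $2R$, which has
dimension at most $N$. Let $s$ be the dimension of the span of all $\calD^\b Q$. The span
of those with $|\b|\leq e$ grows strictly with $e$ until it stabilizes. So there is a basis
$\calD^{\b_1}Q,\dots,\calD^{\b_s}Q$ with all $|\b_a|<s$.

Each $\Delta^{|\b|}\calD^\b Q$ is a polynomial of degree at most $2W+c|\b|$ in $z$. Form
the matrix whose $a$-th row lists the coefficients of $\Delta^{|\b_a|}\calD^{\b_a}Q$ in
the monomials in $t$, and let $F$ be a nonzero $s\times s$ minor. Its degree is as stated.

To find the order of $F$ at $x$, let $\Phi(z)\in\mathrm{GL}_r(K_1[\![z-x]\!])$ be the
fundamental matrix of \eqref{system} with $\Phi(x)=1$. Write
\be
Q(z,\Phi(z)t')=\sum_\lambda g_\lambda(z)\,t'^{\lambda}.
\ee
The substitution $t=\Phi(z)t'$ is invertible over $K_1[\![z-x]\!]$, and it turns $\calD_i$
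into $\pt_i$. Hence the matrix $(\pt^\b g_\lambda)_{\b,\lambda}$ has rank $s$. By the
Wronskian criterion for power series in characteristic zero \cite{BD}, this rank is the
dimension of the $K_1$-span of the series $g_\lambda$.

Setting $t'=\tau$ shows that $f$ lies in that span. Since $f\neq0$, we can choose a basis
$f_1=f,f_2,\dots,f_s$ of it. The matrix that defines $F$ is then the product of
$(\Delta^{|\b_a|}\pt^{\b_a}f_b)_{1\leq a,b\leq s}$ and a matrix over $K_1[\![z-x]\!]$. So
$F$ is divisible by $\det(\pt^{\b_a}f_b)$ in that ring. By Lemma~\ref{lem.vanish}, the
first column of this determinant vanishes to order at least $T-N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}
\label{sub.proofmain}

We use the following theorem of Waldschmidt \cite{Waldschmidt}, which is obvious for
$n=1$. If a nonzero polynomial of degree $D$ vanishes to order at least $e$ at every point
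of a finite set $\Sigma\subset\BC^n$, then some nonzero polynomial of degree at most
$nD/e$ vanishes on $\Sigma$.

Let $\Sigma$ be the set of conjugates of $x$ over $K$. Since $F$ has coefficients in $K$,
it vanishes to order at least $T-N$ on all of $\Sigma$. The ideal of $\Sigma$ is defined
over $K$, so for large $\nu$ we get
\be
\omega(x)\leq\frac{nN(2W+cN)}{T-N}\leq3nNR_0^3\leq3nR_0^{3r+3}.
\ee
By \eqref{R0}, and because $H/\delta\geq1$, this gives $\log\omega(x)\leq cH/\delta$.
\qed

\begin{proof}[Proof of Corollary~\ref{cor.dense}]
By Theorem~\ref{thm.main}, there is an integer $D$ with $\omega(x)\leq D$ for all the
points in question. The polynomials of degree at most $D$ that vanish at the conjugates of
$x$ form a nonzero subspace defined over $K$. It is cut out by at most $\binom{D+n}{n}$
linear forms, each of height at most $DB$, so its Pl\"ucker coordinates have bounded
height. By Northcott's theorem only finitely many subspaces occur. Pick a nonzero
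polynomial in each, and take their product.
\end{proof}

\section{Equations in one variable}
\label{sec.one}

Let $L$ be an operator of order $r$ with coefficients in $K(z)$. A solution \eqref{yser}
gives a solution $Y=(y,y',\dots,y^{(r-1)})$ of the companion system, and $E(Y)$ is
isomorphic to the companion connection of $L_y$. We write $\psi$ for the $p$-curvature.
The entries of $Y_{kp}$ are
\be
\label{entries}
(kp+1)(kp+2)\cdots(kp+i)\,a_{kp+i},\qquad 0\leq i<r .
\ee
So condition (b) of Definition~\ref{def.P} holds if $p^k$ does not divide the denominator
of $a_{kp},\dots,a_{kp+r-1}$. We also have $\omega(x)\geq d(x)/\kappa$. The finitely many
zeros of $\Delta$ have bounded degree, so we may ignore them by enlarging the constants.

\subsection{Proof of Theorem~\ref{thm.log}}
\label{sub.prooflog}

The next lemma is due to Katz \cite[\S13]{Katz:nilp}. We include its short proof.

\begin{lemma}
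\label{lem.log}
Let $(E,\nabla)$ be a connection over $\Qb(z)$ with a regular singular point at which the
local monodromy has a Jordan block of size greater than $k$. Then $\psi^k\neq0$ at all
places above almost all primes.
\end{lemma}

\begin{proof}
Let $w$ be a coordinate on $\mathbb P^1$ that vanishes at the singular point, and put
$\theta=w\pt_w$. Choose a basis of $E$ in which $\nabla(\theta)=\theta+\Gamma(w)$, with
$\Gamma$ regular at $0$ and no two eigenvalues of $\Gamma(0)$ differing by a nonzero
integer. Let $\Gamma(0)=\Gamma_s+\Gamma_n$ be the Jordan decomposition. The local
monodromy is conjugate to $\exp(-2\pi i\,\Gamma(0))$, so $\Gamma_n^k\neq0$.

Modulo almost every prime, $\nabla(\theta)^p-\nabla(\theta)$ is a nonzero scalar multiple
of $\psi$. Its value at $w=0$ is
\be
\Gamma(0)^p-\Gamma(0)=(\Gamma_s^p-\Gamma_s)-\Gamma_n .
\ee
The nilpotent part of this matrix is $-\Gamma_n$, so its $k$-th power is nonzero.
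\end{proof}

A $G$-operator is Fuchsian \cite{Andre:book,DGS}, and so is its right factor $L_y$. Thus
Lemma~\ref{lem.log} applies to $E(Y)$, and condition (a) holds at almost all primes. By
\eqref{entries}, almost every prime of $K$ above an element of $\calP$ lies in
$\calP_k(Y)$. Theorem~\ref{thm.log} now follows from Theorem~\ref{thm.main}, applied to
the finitely many possible values $k<r$. \qed

\subsection{Proof of Theorem~\ref{thm.alg}}
\label{sub.proofalg}

We need two published results.
\begin{itemize}
\item The minimal operator of a $G$-function is a $G$-operator. This is the theorem of the
Chudnovskys \cite{CC:G}; see also \cite[Ch.~VI]{Andre:book}.
\item Let $g$ be a power series over a number field, with a positive radius of convergence
at every place and with integral coefficients at almost all places. If $g'$ is algebraic,
then so is $g$. See \cite[Ch.~VIII]{Andre:book} and \cite{Andre:pcurv}.
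\end{itemize}

Let $y$ satisfy the hypothesis of Conjecture~\ref{conj.main}. A solution at an ordinary
point has a positive radius of convergence at every place. Hence $y$ is a $G$-function,
and $L_y$ is a $G$-operator.

The least common left multiple of two $G$-operators is again one
\cite[Ch.~IV]{Andre:book}. So $L$ has a right factor $L^G$ that is a $G$-operator and is
right-divisible by all the other such factors. It depends only on $L$, it satisfies (GK),
and it annihilates $y$. We may therefore replace $L$ by $L^G$.

Enlarge $K$ so that $L$ factors into absolutely irreducible operators over $K(z)$. By
(GK) there is $\eta>0$ such that each factor with a transcendental solution has nonzero
$p$-curvature on a set of primes of upper density at least $\eta$.

Suppose that $E(Y)$ has a Jordan--H\"older constituent isomorphic to the connection of one
of these factors. This persists after reduction at all places above almost all primes. So
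condition (a) with $k=1$ holds for a set of primes of $K$ of upper density at least
$\eta$. Condition (b) holds at almost all primes by the hypothesis on $y$. Then
$\delta(\calP_1(Y))\geq\eta$, and Theorem~\ref{thm.main} contradicts \eqref{small} if $C$
is large enough.

Hence every irreducible factor of $L_y$ has a basis of algebraic solutions. Let $\Omega$
be the field of algebraic Puiseux series at $x$. The $\Omega$-span of $y,y',y'',\dots$ is
an iterated extension of trivial differential modules over $\Omega$. So it has a basis
$g_1,\dots,g_s$ with
\be
g_i'\in\Omega g_1+\dots+\Omega g_{i-1},\qquad i=1,\dots,s .
\ee
If $y\notin\Omega$, let $g_i$ be the first basis element outside $\Omega$. Then $g_i'$ is
algebraic. Moreover, $g_i$ is an $\Omega$-linear combination of derivatives of $y$.
Substitute $z=x+u^e$ for a suitable $e$, and discard the finitely many negative powers of
$u$. By Eisenstein's theorem, the resulting series satisfies the hypotheses of the second
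result above. So $g_i$ is algebraic, which is a contradiction.

Finally, the points of height at most $B$ that violate \eqref{small} have bounded degree.
They are finite in number by Northcott's theorem. \qed

\subsection{Proof of Corollary~\ref{cor.cases}}
\label{sub.proofcases}

We check (GK) in each case. In case (i) it follows from Lemma~\ref{lem.log}.

In case (ii), let $D$ be a common denominator of the parameters. For large $p$, the
vanishing of the $p$-curvature is equivalent to an interlacing condition on the parameters
that depends only on $p$ modulo $D$. If this condition holds for all invertible classes
modulo $D$, then all solutions are algebraic. Both facts are proved in
\cite[\S5.5]{Katz:esde} and \cite[\S4]{BH}. So, if there is a transcendental solution, the
$p$-curvature is nonzero for almost all primes in some arithmetic progression.

In case (iii), the cohomology of the fibers is the direct sum of a constant connection and
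the vanishing cohomology, and the latter is absolutely irreducible \cite[\S5]{Deligne}. We
may assume that it has infinite monodromy, since otherwise all solutions are algebraic.
Katz \cite[Thm.~5.1]{Katz:alg} proved that a Gauss--Manin connection whose $p$-curvature
vanishes modulo infinitely many rational primes has finite monodromy. So, for almost every
$p$, the $p$-curvature of the vanishing cohomology is nonzero at some prime of $K$ above
$p$. These primes have upper density at least $1/\kappa$. \qed

\subsection{The quintic 3-fold}
\label{sub.quintic}

The operator \eqref{quintic} is an irreducible hypergeometric $G$-operator, and its
monodromy at $z=0$ is a single Jordan block of size $4$. Every nonzero solution has
$L_y=L$, so Theorem~\ref{thm.log} applies with $k=1,2,3$. A root of unity of order
$N\geq3$ has height $0$, and the logarithm of its degree is at least a constant times
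$\log N$. This proves the statement of Section~\ref{sub.example}.

The exponent $3$ is the largest possible. By the bound of Dwork and Robba
\cite[Ch.~IV]{DGS}, for almost all $p$ the denominators of the $a_m$ with $m<p^2$ are not
divisible by $p^4$. So, at a point of small height and large degree, we have determined
the exact power of $p$ in the denominator of $a_0,\dots,a_{p^2-1}$, for all but a small
proportion of the primes and for every nonzero solution.

\subsection{The Legendre family}
\label{sub.legendre}

Our last example proves Remark~\ref{rem.sharp}. Take $K=\BQ$ and
\be
L=z(1-z)\pt^2+(1-2z)\pt-\tfrac14 .
\ee
Its companion system is isomorphic to the Gauss--Manin connection on the first de Rham
cohomology of the Legendre curves $X_z$. It is irreducible and has a logarithmic
singularity, so condition (a) with $k=1$ holds at almost all primes for every nonzero
solution.

Let $N$ be a positive integer, and choose $x$ such that $X_x$ has complex multiplication by
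$\BZ[N\sqrt{-1}]$. This ring acts on $H^1_{\mathrm{dR}}(X_x)$ with two eigenlines, one of
which is the Hodge line. Let $\tau$ span the other, and let $Y$ be the solution with
$Y(x)=\tau$.

For almost every prime $p\equiv1\pmod4$, the curve $X_x$ has ordinary reduction at all
places above $p$. The image of Frobenius on the de Rham cohomology of the reduction is a
line that is stable under endomorphisms and different from the Hodge line. So it is spanned
by the reduction of $\tau$. The $p$-curvature kills the image of Frobenius
\cite{Katz:alg}. Hence $A_p(x)\tau\equiv0\pmod p$, and $Y_p$ is integral at all places
above $p$. Therefore
\be
\delta(\calP_1(Y))\geq\tfrac12 .
\ee

The degree $d(x)$ is at least the class number of $\BZ[N\sqrt{-1}]$, which exceeds
$N^{1/2}$ for large $N$. The curve $X_x$ is related to a fixed curve by an isogeny of
degree $N$, so $h(x)=O(\log N)$. Thus both sides of \eqref{main} have order of magnitude
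$\log N$, and the inequality is optimal up to the value of $C$.

\end{document}
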